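\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\title{\bf Links in homotopy four-balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\def\Z{\mathbb Z}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\cS}{\mathcal{S}}
\newcommand\vsp{\vspace{0.1in}}

\begin{document}
\maketitle
\baselineskip 14pt

\section{Introduction}

In \cite{Kh} and \cite{Jacobsson} Khovanov and Jacobsson showed that link
cobordisms act on Khovanov homology, and Rasmussen \cite{Rasmussen} used
these maps to bound the genus of surfaces in the four-ball. Freedman, Gompf,
Morrison and Walker \cite{FGMW} then proposed to recognize an exotic homotopy
four-ball by finding a link on its boundary which bounds a simpler surface
there than in the standard ball.

In this paper we prove that such links exist for every homotopy ball that
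does not embed in $S^4$, and only for those. Simplicity is measured by the Euler
characteristic, and the gap can be made arbitrarily large. More generally,
for a closed simply connected smooth 4-manifold $M$ let $\chi_M(L)$ be the
largest Euler characteristic of a surface, without closed components, that a
link $L$ bounds in punctured $M$. We show that $\chi_M\le \chi_N$ exactly when
$M$ is a connected summand of $N$. Thus the function $\chi_M$ determines the
smooth manifold $M$ up to homotopy sphere summands.

OpenAI \cite{OpenAI} recently announced a homotopy 4-sphere whose skein lasagna
module, an invariant built from Khovanov's cobordism maps \cite{MWW}, is
infinite-dimensional. Granting this, our theorem gives links whose slice Euler
characteristic in a homotopy ball exceeds the one in the standard ball. Only
this application depends on \cite{OpenAI}. We do not settle the original form
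of the question, which asks for a knot, or for a link bounding disjoint disks.

When $M$ has a handle decomposition without 1-handles, it is well known that
the framed attaching link of the 2-handles, together with the trace embedding
lemma, tests for $M$; compare \cite{FGMW} and \cite{MP}. We make no assumption on handles. Manolescu, Marengon and
Piccirillo \cite{MMP} distinguished one exotic pair by the knots that bound
null-homologous disks, and Lidman and Piccirillo \cite{LP} used sliceness of a
knot to distinguish two manifolds with the same cohomology ring. Describing an
embedding of a handlebody by planar surfaces is an idea related to the relative
slice problem of Freedman and Lin \cite{FL}.

\section{Fillings and traces}

All manifolds and links are smooth, compact and oriented, and maps between
4-manifolds preserve orientation. The letters $M$ and $N$ always denote closed,
connected, simply connected 4-manifolds.

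Fix an embedding of the standard 4-ball $B$ in $M$ and let
$M^{\circ}=M\setminus \mathrm{int}\,B$. By the disk theorem, nothing depends on
this choice. Links lie in $S^3=\partial B$, and $|L|$ is the number of
components of $L$. Note that $M^{\circ}$ embeds in $N$ if and only if
$N\cong M\# M'$ for some $M'$.

A \emph{filling} of $L$ in $M$ is a properly embedded surface
$F\subset M^{\circ}$ with $\partial F=L$ and no closed components. If $F$ has
$s$ components and the sum of their genera is $g$, then
\begin{equation}\label{euler}
 \chi(F)=2s-2g-|L|.
\end{equation}
We call $F$ \emph{planar} if $g=0$. Let $\chi_M(L)$ be the maximum of $\chi(F)$
over all fillings of $L$ in $M$. For $M=S^4$ this is the usual slice Euler
characteristic, denoted $\chi_4(L)$.

Coning off $\partial F$ in $B$ gives a class $[F]\in H_2(M)$. If $F$ and $F'$
are transverse fillings of disjoint links, then
\begin{equation}\label{linking}
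 [F]\cdot [F']=F\cdot F'+\lk(\partial F,\partial F'),
\end{equation}
where $F\cdot F'$ is the signed number of intersection points in $M^{\circ}$.

The \emph{trace} $\Tr(F)\subset M$ is the union of $B$ and a tubular
neighborhood of $F$. The next proposition is the trace embedding lemma, with
planar surfaces in place of disks.

\begin{prop}\label{trace}
Let $P$ and $Q$ be planar fillings of one link, in $M$ and in $N$ respectively,
with components $P_1,\dots,P_r$ and $Q_1,\dots,Q_r$. Suppose that
$\partial P_i=\partial Q_i$ and $[P_i]^2=[Q_i]^2$ for all $i$. Then
$\Tr(P)\cong\Tr(Q)$.
\end{prop}

\emph{Proof:} The surfaces $P_i$ and $Q_i$ are connected and planar and have the
same oriented boundary, so some diffeomorphism $P_i\to Q_i$ is the identity on
the boundary. Frame the link arbitrarily. Apply (\ref{linking}) to each surface
and a pushoff extending this framing. We find that the normal bundles of $P_i$
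and $Q_i$ have equal relative Euler numbers. Hence the identification of
these bundles over the boundary extends to a bundle isomorphism. These
isomorphisms and the identity of $B$ glue to a diffeomorphism of traces.
$\square$

\begin{prop}\label{engulf}
For every $M$ there is a planar filling $P$ in $M$ of a nonempty link such that
$M^{\circ}$ embeds in $\Tr(P)$.
\end{prop}

\emph{Proof:} First, any submanifold of $M$ made of one 0-handle and some
1-handles lies in the interior of a ball. Indeed, the complement of the
0-handle is simply connected. The core arcs of the 1-handles are therefore
homotopic, rel endpoints, to disjoint arcs in a collar of the 0-handle. In
dimension four a generic homotopy of arcs is an isotopy. After the 1-handles
are made thin, an ambient isotopy carries the whole submanifold into a slightly
enlarged 0-handle.

Choose a handle decomposition of $M$ with one 0-handle and one 4-handle. Let
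$H$ be the union of the handles of index at most $1$, let $W$ be the union of
those of index at most $2$, and let $E$ be the union of the core disks of the
2-handles. Turned upside down, the 3- and 4-handles form a submanifold as in the
previous paragraph, so they lie in a ball. Therefore $M^{\circ}$ embeds in $W$.

The handlebody $H$ also lies in the interior of a ball. Take this ball to be
$B$, perturbed so that $\partial B$ is transverse to $E$, and put
$P=E\setminus \mathrm{int}\,B$. Since $\partial E\subset H$, the surface $P$ is
properly embedded in $M\setminus\mathrm{int}\,B$. As a subsurface of a union of
disks, it is planar and has no closed components. If it is empty, replace it by
a boundary-parallel disk.

The interior of $\Tr(P)$ contains $H\cup E$. It thus contains the union of $H$
with sufficiently thin 2-handles around $E$, and this union is diffeomorphic to
$W$. $\square$

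\section{Local knots}

The number $\chi_N(L)$ does not say which components of $L$ lie on the same
component of a filling. We will recover this information by tying trefoils.

Let $\sigma_K(z)$ be the Tristram--Levine signature of a knot $K$, let
$\omega=e^{2\pi i/5}$, and set
\begin{equation*}
 \rho(K)=3\sigma_K(\omega)-2\sigma_K(\omega^2).
\end{equation*}
The invariant $\rho$ is additive under connected sum and changes sign under
reflection. The signature function of a trefoil jumps only at $e^{\pm\pi i/3}$.
So one of the two trefoils, which we call $T$, has
$\sigma_T(\omega)=\sigma_T(\omega^2)=2$ and $\rho(T)=2$. Its mirror image is
denoted $\overline{T}$.

\begin{prop}\label{signature}
If a knot $K$ has a filling $F$ of genus $g$ in $N$, and $[F]$ is divisible by
$5$, then
\begin{equation*}
 |\rho(K)|\le 6\,b_2(N)+10g.
\end{equation*}
\end{prop}

\emph{Proof:} We use the inequality of Gilmer and Viro (see \cite{Gilmer} and
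\cite[Section 3]{MMP}). If $H_1(N)=0$ and $[F]$ is divisible by a prime power
$d$, it states that
\begin{equation*}
 \Bigl|\,\sigma_K(e^{2\pi i j/d})+\sigma(N)-\frac{2j(d-j)}{d^2}\,[F]^2\Bigr|
 \le b_2(N)+2g,\qquad 0<j<d.
\end{equation*}
Orientation conventions may replace $K$ by its mirror image here, which does not
affect the conclusion. For $d=5$ and $j=1,2$ the coefficients of $[F]^2$ are
$8/25$ and $12/25$. Three times the first expression minus twice the second
equals $\rho(K)+\sigma(N)$, which is thus at most $5(b_2(N)+2g)$ in absolute
value. Finally, $|\sigma(N)|\le b_2(N)$. $\square$

\vsp

A \emph{weight} on a link $L$ is an integer-valued function $w$ on the set of
its components. For a sublink $S$ let $w(S)$ be the sum of the values of $w$ on
the components of $S$. Form the link $L^w$ by tying $w(c)$ local copies of $T$
in each component $c$ with $w(c)\ge 0$, and $|w(c)|$ local copies of
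$\overline{T}$ in each of the others. We identify the components of $L^w$ with
those of $L$.

\begin{prop}\label{tie}
Let $L$ be partitioned into sublinks $L_1,\dots,L_k$, and let $w$ be a weight
with $w(L_i)=0$ for all $i$. The sublinks $L_i$ of $L$ bound disjoint connected
planar surfaces in $N^{\circ}$ if and only if the corresponding sublinks of
$L^w$ do.
\end{prop}

\emph{Proof:} Suppose the surfaces exist for $L$. If $w\ne 0$, some $L_i$ has
components $c,c'$ with $w(c)>0>w(c')$. Join them by an arc in the $i$-th
surface. A neighborhood of this arc in $N^{\circ}$ has the form $I\times D^3$
and meets the surfaces in $I\times(\mbox{diameter})$. Replace the diameter by an
arc tied in a trefoil. The two ends of $I\times D^3$ receive opposite
orientations from $S^3$, so for one choice of the trefoil this ties $T$ in $c$
and $\overline{T}$ in $c'$. The surfaces remain disjoint, connected and planar.
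Induction on $\sum_c|w(c)|$ gives surfaces for $L^w$.

Conversely, surfaces for $L^w$ give surfaces for $(L^w)^{-w}$. This link is $L$
with several local summands $T\#\overline{T}$, so it is concordant to $L$. Add
the concordance in a collar of $S^3$. $\square$

\section{The test links}\label{test}

Fix $M$ and integers $b\ge 0$ and $t\ge 1$. We now construct a link
$L=L(M,b,t)$.

Take the filling $P$ of Proposition~\ref{engulf}, with components
$P_1,\dots,P_r$, and put
\begin{equation*}
 D=5^b,\qquad m=2t+3D+b+1,\qquad R=mr.
\end{equation*}
Trivialize the normal bundle of $P$ and form $m$ disjoint parallel copies
$P_{i,1},\dots,P_{i,m}$ of each $P_i$. Let $\Lambda$ be the boundary of their
union and $\ell=|\Lambda|$. The $R$ sublinks $\Lambda_{i,a}=\partial P_{i,a}$
will be called \emph{blocks}.

For each nonempty sublink $S\subset\Lambda$ choose $|S|-1$ oriented bands that
join $S$ into a knot $K_S$. The rest of $\Lambda$ is ignored in this choice.
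Pick an integer
\begin{equation}\label{constant}
 C>\max_S|\rho(K_S)|+6b+10(2\ell+t).
\end{equation}

Mark one component in each block, and list the unmarked components of $\Lambda$
as $c_1,c_2,\dots$. Set $w(c_j)=3^jC$, and define $w$ on the marked components
so that every block has total weight $0$. For any sublink $S$,
\begin{equation*}
 w(S)=C\sum_j\epsilon_j3^j,\qquad \epsilon_j\in\{-1,0,1\},
\end{equation*}
where $\epsilon_j=0$ exactly when $S$ contains both or neither of $c_j$ and the
marked component of its block. Such a sum vanishes only if all $\epsilon_j$ do.
Therefore,
\begin{equation}\label{gap}
 |w(S)|\ge C\quad\mbox{unless $S$ is a union of blocks.}
\end{equation}

Define $L=\Lambda^w$ and $\chi_0=2R-\ell$. By Proposition~\ref{tie}, $L$ has a
planar filling in $M$ with $R$ components, so that $\chi_M(L)\ge\chi_0$.

\begin{theorem}\label{main}
Let $b_2(N)\le b$. If $M$ is a connected summand of $N$, then
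$\chi_N(L)\ge\chi_0$. Otherwise,
\begin{equation*}
 \chi_N(L)\le\chi_0-2t.
\end{equation*}
\end{theorem}

The proof occupies Section~\ref{proof}.

A filling in $M$ misses some point of $M^{\circ}$, and a connected sum can be
formed at that point. Thus $\chi_M\le\chi_{M\# M'}$ on all links. This gives the
first claim of the theorem. Since $t$ is arbitrary, we also obtain

\begin{corollary}\label{order}
If $M$ is a connected summand of $N$, then $\chi_M\le\chi_N$. If it is not,
then $\chi_M-\chi_N$ is unbounded from above.
\end{corollary}

\begin{corollary}\label{complete}
The functions $\chi_M$ and $\chi_N$ are equal if and only if there are homotopy
4-spheres $\Sigma,\Sigma'$ with $N\cong M\#\Sigma$ and $M\cong N\#\Sigma'$.
\end{corollary}

\emph{Proof:} By Corollary~\ref{order}, equality holds if and only if each
manifold is a summand of the other. The complementary summands are then simply
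connected and have $b_2=0$. $\square$

\vsp

\emph{Remark:} Connected sum with a homotopy sphere does not change
Seiberg--Witten invariants \cite{KMT}. So $\chi_M$ distinguishes every exotic
pair of simply connected manifolds with $b_2^+>1$ that these invariants
distinguish, for instance infinitely many of the homotopy K3 surfaces of
Fintushel and Stern \cite{FS}.

\vsp

We now take $N=S^4$ and $b=0$.

\begin{corollary}\label{ball}
Let $\Sigma$ be a homotopy 4-sphere. If $\Sigma^{\circ}$ embeds in $S^4$, then
$\chi_{\Sigma}=\chi_4$. If it does not, then for every $t\ge1$ some link $L$
has a planar filling $F$ in $\Sigma$ with
\begin{equation*}
 \chi(F)\ge\chi_4(L)+2t.
\end{equation*}
The number of components of $L$ grows linearly in $t$.
\end{corollary}

Let $\cS(M)$ be the Khovanov skein lasagna module of $M$ over a field, as
defined by Morrison, Walker and Wedrich \cite{MWW}. Manolescu and Neithalath
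\cite{MN} proved that $\cS(S^4)$ is one-dimensional and that
$\cS(M\# M')\cong\cS(M)\otimes\cS(M')$. If $\Sigma^{\circ}$ embeds in $S^4$,
then $\Sigma\#\Sigma'\cong S^4$ for some $\Sigma'$, and so $\dim\cS(\Sigma)=1$.
Hence

\begin{corollary}\label{exotic}
If $\Sigma$ is a homotopy 4-sphere with $\dim\cS(\Sigma)\ne1$, then
$\chi_{\Sigma}-\chi_4$ is nonnegative and unbounded.
\end{corollary}

The preprint \cite{OpenAI} announces homotopy spheres containing a torus with
the following property: the surfaces made of $j$ oppositely oriented pairs of
parallel copies of the torus, $j=0,1,2,\dots$, are linearly independent in the
lasagna module. We take this statement from the account in
\cite[Section 2.3]{Wang} and have not verified its proof. Any such sphere
satisfies the hypothesis of Corollary~\ref{exotic}.

For the resulting links, every upper bound on $\chi_4$ that remains valid in all
homotopy balls is off by at least $2t$.

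\section{Proof}\label{proof}

We keep the notation of Section~\ref{test} and call the sublinks of $L$ that
correspond to the $\Lambda_{i,a}$ blocks as well. Suppose that $b_2(N)\le b$
and that $L$ has a filling $F$ in $N$ with $\chi(F)>\chi_0-2t$. We must embed
$M^{\circ}$ in $N$.

Let $F$ have $s$ components and total genus $g$. By (\ref{euler}),
\begin{equation}\label{start}
 R-s+g<t.
\end{equation}
Every component of $F$ has boundary, so $s\le\ell$ and $g\le\ell+t$.

\vsp

\emph{Step 1. If $G$ is a nonempty union of components of $F$ and $[G]$ is
divisible by $5$, then $\partial G$ is a union of blocks.}

Let $S\subset\Lambda$ be the sublink corresponding to $\partial G$. Discard the
rest of $F$, slide the local trefoils away from the bands chosen for $S$, and
attach these bands to $G$ in a collar of $S^3$. We get a filling $G'$ of a knot
$K$, the connected sum of $K_S$ with the trefoils tied in $S$. Thus,
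\begin{equation*}
 \rho(K)=\rho(K_S)+2w(S).
\end{equation*}
The surface $G'$ is connected and $[G']=[G]$. If $G$ has $k$ components and
total genus $h$, then $G'$ has genus $h+|S|-k\le 2\ell+t$.
Proposition~\ref{signature} and (\ref{constant}) give $2|w(S)|<C$. By
(\ref{gap}), $S$ is a union of blocks.

\vsp

\emph{Step 2. Call a block good if it is the entire boundary of a planar
component of $F$. Fewer than $2t+3D$ blocks fail to be good.}

Consider the bipartite graph whose vertices are the $R$ blocks and the $s$
components of $F$. Each component of $L$ gives an edge, which joins its block to
the component of $F$ on which it lies. There are no isolated vertices. Call the
connected components of this graph \emph{clusters}, and let $q$ be their number.
Then $q\le R$ and $q\le s$.

Omit one component of $F$ from each cluster and list the remaining ones as
$G_1,\dots,G_{s-q}$. If the boundary of a union of components of $F$ is a union
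of blocks, then that union contains all or none of the surfaces of each cluster.
By Step 1, no nonempty union of the $G_j$ has class divisible by $5$. So the
$s-q+1$ partial sums
\begin{equation*}
 0,\quad [G_1],\quad [G_1]+[G_2],\quad\dots,\quad [G_1]+\dots+[G_{s-q}]
\end{equation*}
are distinct in $H_2(N)/5H_2(N)$, a group of order at most $D$. Together with
(\ref{start}) this gives
\begin{equation}\label{counts}
 s-q<D,\qquad (R-q)+g<t+D.
\end{equation}

A block that is not good is of one of three kinds.

(a) Its cluster contains another block. A cluster with $k\ge2$ blocks
contributes $k-1\ge k/2$ to $R-q$, so there are at most $2(R-q)$ such blocks.

(b) It is the only block in a cluster with at least two surfaces. There are at
most $s-q$ such blocks.

(c) It is the only block in a cluster with one surface, and this surface has
positive genus. There are at most $g$ such blocks.

By (\ref{counts}), the total is less than $2(t+D)+D$.

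\vsp

\emph{Step 3. For each $i$ there is an index $a(i)$ such that the blocks
$\Lambda_{i,a(i)}$ of $\Lambda$ bound disjoint connected planar surfaces in
$N^{\circ}$ whose classes have squares $[P_i]^2$.}

Keep only the components of $F$ bounded by good blocks, and remove the trefoils
using Proposition~\ref{tie}. We obtain disjoint connected planar surfaces
$Q_{i,a}\subset N^{\circ}$ with $\partial Q_{i,a}=\Lambda_{i,a}$, one for each
good block.

Fix $i$ and let $n=[P_i]^2$. By Step 2 and the choice of $m$, the surface
$Q_{i,a}$ is defined for at least $b+2$ values of $a$. For two distinct such
values, formula (\ref{linking}), applied first in $N$ and then in $M$, gives
\begin{equation*}
 [Q_{i,a}]\cdot[Q_{i,a'}]=\lk(\Lambda_{i,a},\Lambda_{i,a'})
 =[P_{i,a}]\cdot[P_{i,a'}]=n.
\end{equation*}
The Gram matrix of the classes $[Q_{i,a}]$ has rank at most $b$. Subtract from it
the matrix all of whose entries equal $n$. The difference is diagonal, has size
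at least $b+2$, and has rank at most $b+1$. One of its diagonal entries
therefore vanishes, that is, $[Q_{i,a}]^2=n$ for some $a=a(i)$.

\vsp

Finally, set $Q=\bigcup_iQ_{i,a(i)}$ and $P'=\bigcup_iP_{i,a(i)}$. These planar
fillings satisfy the hypotheses of Proposition~\ref{trace}, and $P'$ is isotopic
to $P$ through properly embedded surfaces. Hence
\begin{equation*}
 \Tr(P)\cong\Tr(P')\cong\Tr(Q)\subset N.
\end{equation*}
By Proposition~\ref{engulf}, $M^{\circ}$ embeds in $\Tr(P)$. It therefore embeds
in $N$, and $M$ is a connected summand of $N$. $\square$

\end{document}
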